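\documentclass[a4paper,12pt]{amsart}
\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}

\title[Stationary Solutions of the Benjamin--Ono Hierarchy]{Bounded Stationary Solutions of the Benjamin--Ono Hierarchy with Applications to Multisolitons and Traveling Waves}
\author{Claude}
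\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Benjamin--Ono analogue of Novikov's theorem on the stationary Korteweg--de Vries equations. For every finite linear combination of the flows of the Benjamin--Ono hierarchy, we determine all bounded stationary solutions on the line, without assuming decay, periodicity, symmetry or a sign. They are multiphase profiles, possibly carrying solitons, and are given by an explicit Wronskian. The case of lowest order is the theorem of Amick and Toland. We then give two applications. First, in the natural energy space, every nonzero critical point of a linear combination of the conservation laws is a multisoliton. Second, we list the bounded traveling waves of each flow, and find that they have at most two phases.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The Benjamin--Ono (BO) equation
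\begin{equation}\label{BO}
\partial_tu=\partial_x\bigl(|D|u-u^2\bigr)\tag{BO}
\end{equation}
goes back to the work of Benjamin \cite{Be}, Davis--Acrivos \cite{DA} and Ono \cite{On} on long internal waves in a deep fluid. The unknown $u(t,x)$ is real, and $|D|$ has symbol $|\xi|$. The Cauchy problem is globally well-posed in $H^s$ for $s>-1/2$, on the torus \cite{GKT} and on the line \cite{KLV}. The equation has a Lax pair \cite{BK,Na} and an explicit solution formula \cite{Ge}. Its conservation laws $E_0,E_1,\dots$ generate the commuting flows
\begin{equation}\label{hier}
\partial_tu=\partial_x\nabla E_n(u)
\end{equation}
of the BO hierarchy, among which \eqref{BO} is the case $n=1$. We study the \emph{stationary equations}
\begin{equation}\label{stat}
\nabla E_n(u)+\mu_{n-1}\nabla E_{n-1}(u)+\dots+\mu_0\nabla E_0(u)=\text{constant},\qquad \mu_j\in\R .
\end{equation}

For the Korteweg--de Vries (KdV) hierarchy, the corresponding equations are ordinary differential equations. Novikov \cite{No} and Lax \cite{Lax} discovered that their periodic solutions are finite-gap potentials, and their integration is the origin of finite-gap theory \cite{DMN}. Equation \eqref{stat} is nonlocal, so it is not even clear that its bounded solutions depend on finitely many parameters. For $n=1$, Amick and Toland \cite{AT} proved that these solutions are the constants, the solitons and Benjamin's periodic waves.

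For $n\ge2$, the classification results that we know concern traveling waves of a single flow, with a prescribed behavior at infinity. Gassot \cite{Ga} found the periodic traveling waves for $n=2$, using the Birkhoff coordinates of G\'erard and Kappeler \cite{GK}. G\'erard and He \cite{GH} showed that, for every $n$, the nonzero traveling waves of \eqref{hier} in $H^s(\R)$, $s>n+\frac12$, are solitons.

We solve \eqref{stat} in the class of bounded functions, for all orders and all coefficients. We then deduce a uniqueness theorem for multisolitons and a classification of bounded traveling waves. We first fix some notation, which is needed to give a meaning to \eqref{stat} when $u$ does not decay.

\subsection{Notation}
We write $D=-i\partial_x$, $\C_\pm=\{\pm\im x>0\}$ and $\langle f,g\rangle=\int_\R f\bar g\,dx$, and $\|\cdot\|$ is the $L^2$ norm. The support of the Fourier transform of a tempered distribution $f$ is denoted by $\spec f$. Let $L^2_\pm$ be the Hardy spaces of $\C_\pm$, and let $\Pi$ and $\Pi_-$ be the orthogonal projectors onto $L^2_+$ and $L^2_-$. We set $H^s_\pm=H^s\cap L^2_\pm$, and $H^\infty$ stands for $\bigcap_sH^s$. For $\zeta\in\C_+$, the function
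$$
k_\zeta(x)=\frac{i}{2\pi(x-\bar\zeta)},\qquad \|k_\zeta\|^2=\frac1{4\pi\im\zeta},
$$
satisfies $f(\zeta)=\langle f,k_\zeta\rangle$ for all $f\in L^2_+$.

For non-integer $s>0$, $C_b^s$ is the H\"older space of bounded functions on $\R$, and $C_b^\infty=\bigcap_sC^s_b$. For $s>1$, the formula
$$
|D|f(x)=\frac1{2\pi}\int_\R\frac{2f(x)-f(x+h)-f(x-h)}{h^2}\,dh
$$
defines $|D|:C^s_b\to C_b^{s-1}$. Let $\cH_\pm$ be the algebra of those $f\in C_b^\infty$ which have a bounded holomorphic extension to $\C_\pm$. Let $\cA_\pm\subset\cH_\pm$ be the ideal of functions which tend to $0$ uniformly as $\im x\to\pm\infty$. By Liouville's theorem, $\cA_+\cap\cA_-=\{0\}$. The operator
$$
D_\pm=\tfrac12(|D|\pm D)
$$
maps $C_b^\infty$ into $\cA_\pm$ and vanishes on $\cH_\mp$. Indeed, the extension of $D_\pm f$ to $\C_\pm$ is $-\frac1{2\pi}\int f(x')(x'-x)^{-2}dx'$.

By a \emph{series} we mean a formal sum $f=\sum_{j\le j_0}f_jz^j$ with $f_j\in C_b^\infty$. We set $\Res f=f_{-1}$ and $f^*=\sum\bar f_jz^j$.

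For a bounded real function $u$, the Lax operator
$$
Lf=L_uf=Df-\Pi(uf),\qquad f\in H^1_+,
$$
is self-adjoint on $L^2_+$, and $L\ge-\|u\|_{L^\infty}$. For decaying $u$, the conservation laws are $E_n(u)=\langle L^n\Pi u,\Pi u\rangle$. We also use the differential operator $A=u-D$, which satisfies
\begin{align}
Af&=-Lf+\Pi_-(uf),\qquad f\in H^1_+,\label{AL}\\
D(f\bar g)&=f\,\overline{Ag}-(Af)\,\bar g .\label{green}
\end{align}

\subsection{The stationary equations}
We define the hierarchy for bounded $u$ through the transformation of Bock and Kruskal \cite{BK}, see also \cite{KLV}. There is a unique formal solution $\rho=\sum_{j\ge0}\rho_jz^{-j}$, with $\rho_0=1$, of
\begin{equation}\label{BKeq}
(z+u)\rho-\tfrac12|D|\rho-\tfrac12\rho\,|D|\log\rho=z .
\end{equation}
Its coefficients are computed recursively, using only products and $|D|$:
$$
\rho_1=-u,\qquad\rho_2=u^2-|D|u,\qquad
\rho_3=\partial_x^2u+\tfrac32u|D|u+\tfrac34|D|(u^2)-u^3 .
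$$
The coefficient $\rho_j$ is defined for $u\in C_b^s$, $s>j-1$. For $u\in H^\infty$ one has $\rho_{n+1}=-\nabla E_n(u)$, as we recall in Section~\ref{sec:lax}. Given a real polynomial $F(z)=\sum F_jz^j$, we set
$$
G_F(u)=\sum_jF_j\rho_j=\Res\bigl(F\rho/z\bigr).
$$
Thus \eqref{stat} states that $G_F(u)$ is constant, where
\begin{equation}\label{Fmu}
F(z)=z^{n+1}+\mu_{n-1}z^n+\dots+\mu_0z .
\end{equation}

\begin{definition}[Multiphase profiles]\label{def}
A \emph{datum} consists of an integer $N\ge0$, real numbers $\theta_1,\dots,\theta_N$, and real numbers
$$
\alpha_1\le\beta_1<\alpha_2\le\beta_2<\dots<\alpha_N\le\beta_N<a .
$$
We call the index $j$ a \emph{band} if $\alpha_j<\beta_j$, and a \emph{point} if $\alpha_j=\beta_j$. Set
$$
Q(z)=(z-a)\prod_{j=1}^N(z-\alpha_j)(z-\beta_j)
$$
and
$$
\varphi_j(x)=
\begin{cases}
\dfrac{e^{-i\alpha_jx}}{|Q'(\alpha_j)|^{1/2}}-e^{i\theta_j}\dfrac{e^{-i\beta_jx}}{|Q'(\beta_j)|^{1/2}}&\text{for a band},\\[12pt]
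(x-\theta_j-i\eta_j)\,e^{-i\alpha_jx},\quad \eta_j=\dfrac{Q'''(\alpha_j)}{6Q''(\alpha_j)},&\text{for a point}.
\end{cases}
$$
Let $\tau=\det(\partial_x^{l-1}\varphi_j)_{1\le j,l\le N}$, with $\tau=1$ if $N=0$. The \emph{multiphase profile} of the datum is
\begin{equation}\label{profile}
u(x)=-a-\sum_{j=1}^N(\alpha_j+\beta_j)-2\im\frac{\tau'(x)}{\tau(x)} .
\end{equation}
\end{definition}

We shall see that \eqref{profile} always belongs to $C_b^\infty$. We can now state the classification.

\begin{theorem}[Classification of bounded stationary solutions]\label{thm:main}
Let $F$ be a real polynomial of degree $d\ge2$, and let $u\in C_b^s$ be real, with $s>d-1$. Then $G_F(u)$ is constant if and only if $u$ is a multiphase profile whose datum satisfies
\begin{equation}\label{chord}
F(\alpha_j)=F(\beta_j)\ \text{ for every band},\qquad F'(\alpha_j)=0\ \text{ for every point}.
\end{equation}
In this case $N\le d-1$, $G_F(u)=F(a)$, and
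\begin{equation}\label{spectrum}
\sigma(L_u)=[\alpha_1,\beta_1]\cup\dots\cup[\alpha_N,\beta_N]\cup[a,\infty).
\end{equation}
\end{theorem}

\begin{remark}
Geometrically, the intervals $[\alpha_j,\beta_j]$ are the projections of horizontal chords of the graph of $F$, and a soliton is a chord of length zero. The equation $|D|u+u=u^2$ reads $G_F(u)=0$ with $F=z^2+z$. The root $a=-1$ gives only $u=1$. The root $a=0$ gives $u=0$, the soliton $2/(1+x^2)$, and the periodic waves attached to the intervals $[-\frac{1+\kappa}2,-\frac{1-\kappa}2]$, $0<\kappa<1$. This is the list of Amick and Toland.
\end{remark}

\begin{remark}
The profiles themselves are known. With bands only, they are the multiphase solutions of Satsuma--Ishimori \cite{SI} and Dobrokhotov--Krichever \cite{DK} at a fixed time. Their spectral theory is studied in \cite{GK,Mo}, and solitons on a periodic background are constructed in \cite{CP}. What is new in Theorem~\ref{thm:main} is that there are no other solutions. Since \eqref{chord} imposes only $N$ linear conditions on $F'$, every profile solves some stationary equation. The theorem therefore characterizes this family.
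\end{remark}

\begin{remark}
The proof uses neither the maximum principle nor inverse spectral theory. We conjugate the spectral measure of $L$ by $e^{i\lambda x}$, and obtain a measure $\Gamma$ whose values are nonnegative kernels. For a stationary solution, we show that $\int_{-\infty}^{\lambda}F'\,d\Gamma$ has rank at most one for almost every $\lambda$. As $F'$ changes sign only finitely many times, all the values of $\Gamma$ then have their range in one finite-dimensional space.
\end{remark}

\subsection{Uniqueness of multisolitons}
An $N$-soliton is a function of the form
\begin{equation}\label{Nsol}
u(x)=\sum_{j=1}^N\frac{2\im\zeta_j}{|x-\zeta_j|^2},\qquad\zeta_j\in\C_+,
\end{equation}
see \cite{Su}. Matsuno \cite{Ma} showed that each $N$-soliton is a critical point of a linear combination of $E_0,\dots,E_N$. This variational principle underlies the stability theorems of Neves--Lopes \cite{NL} and Lan--Wang \cite{LW}. Badreddine, Killip and Vi\c{s}an \cite{BKV} characterized multisolitons as the minimizers of a different problem, in which eigenvalues of $L$ are prescribed. These results do not decide whether Matsuno's functionals have other critical points. For the fourth-order stationary KdV equation, the analogous question was answered by Albert and Nguyen \cite{AN}. For the BO hierarchy, we answer it at every order.

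\begin{theorem}\label{thm:sol}
Let $n\ge1$ and $\mu_0,\dots,\mu_{n-1}\in\R$. The critical points of $E_n+\sum_{j<n}\mu_jE_j$ on $H^{n/2}(\R,\R)$ are exactly the multiphase profiles with $a=0$ and no band, for which $\alpha_1<\dots<\alpha_N<0$ are roots of
$$
(n+1)\lambda^n+\sum_{j=0}^{n-1}(j+1)\mu_j\lambda^j .
$$
In particular, every nonzero critical point is an $N$-soliton with $N\le n$.
\end{theorem}

\subsection{Bounded traveling waves}
Our last result describes the solutions $u(x-ct)$ of a single flow.

\begin{theorem}\label{thm:tw}
Let $n\ge1$, $c\in\R$, and let $u\in C^s_b$ be real and nonconstant, with $s>n$. Then $u(x-ct)$ solves \eqref{hier} if and only if one of the following holds.
\begin{enumerate}
\item For some $\alpha<a$ and $\theta\in\R$,
$$
u(x)=-a+\frac{2b}{(x-\theta)^2+b^2},\qquad b=\frac1{2(a-\alpha)},\qquad c=-(n+1)\alpha^n .
$$
\item For some $\alpha<\beta<a$ and $\theta\in\R$, with $\kappa=\beta-\alpha$ and $r=\sqrt{(a-\beta)/(a-\alpha)}$,
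$$
u(x)=-a+\frac{\kappa(1-r^2)}{1-2r\cos(\kappa x-\theta)+r^2},\qquad c=-\frac{\beta^{n+1}-\alpha^{n+1}}{\beta-\alpha}.
$$
\item The integer $n$ is even, $c<0$, and $u$ is a multiphase profile with $N=2$ which satisfies \eqref{chord} for $F=z^{n+1}+cz$.
\end{enumerate}
Moreover, a multiphase profile is $2\pi$-periodic if and only if all the numbers $\beta_j-\alpha_j$ are positive integers.
\end{theorem}

\begin{remark}
Case (3) occurs for every even $n$ and every $c<0$, because each of the two critical points of $F$ is surrounded by horizontal chords of every small length. It includes quasi-periodic waves, solitons on a periodic wave, and pairs of solitons on a nonzero constant. Restricting the theorem to decaying functions gives back the classification of \cite{GH}. Restricting it to periodic functions extends the bound of two gaps in \cite{Ga} to all flows.
\end{remark}

\subsection{Structure of the paper}
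Section~\ref{sec:lax} constructs a Lax pair of differential operators for bounded potentials. Section~\ref{sec:res} establishes two properties of $L$ which hold for every such potential. In Section~\ref{sec:spec}, we combine them with the stationary equation to describe the spectral measure. Theorem~\ref{thm:main} is proved in Section~\ref{sec:class}, and Theorems~\ref{thm:sol} and~\ref{thm:tw} in Section~\ref{sec:appl}. The Appendix shows that stationary solutions are smooth. Accordingly, $u$ is a real function in $C_b^\infty$ unless we say otherwise.

\section{The Lax pair}\label{sec:lax}
Since $\rho D\log\rho=D\rho$, equation \eqref{BKeq} is equivalent to
\begin{equation}\label{BK2}
(z+u-D_+\log\rho)\,\rho=z+D_-\rho .
\end{equation}
We begin with a way of recognizing its solution.

\begin{lemma}\label{lem:rho}
Let $m=z^N+\cdots$ be a series with coefficients in $\cH_+$, and let $\tilde m=(z+A)m$. Assume that there is a series $q$ with real constant coefficients such that $\tilde mm^*-q$ has its coefficients in $\cA_-$. Then $\rho=zmm^*/q$ and $D_+\log\rho=Dm/m$.
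\end{lemma}

\begin{proof}
By \eqref{green}, $m\tilde m^*-\tilde mm^*=D(mm^*)$. As $D=D_+-D_-$, this gives
$$
m\tilde m^*-q-D_+(mm^*)=\tilde mm^*-q-D_-(mm^*).
$$
The left side has its coefficients in $\cA_+$ and the right side in $\cA_-$, so both vanish. The leading term of $q$ is $z^{2N+1}$. Hence $\varrho=zmm^*/q$ has leading term $1$, and
$$
(z+u-Dm/m)\,\varrho=z\tilde mm^*/q=z+D_-\varrho .
$$
Finally, $\log(z^{-N}m)$ has its coefficients in $\cH_+$, so that $D_+\log\varrho=Dm/m$. Thus $\varrho$ solves \eqref{BK2}.
\end{proof}

For example, let $u\in H^\infty$, $f_j=L^j\Pi u$ and $m=1-\sum_{j\ge0}f_jz^{-j-1}$. By \eqref{AL}, $\tilde m-z$ has its coefficients in $H^\infty_-$. The lemma applies with $q=z$, and yields
\begin{equation}\label{grad}
-\rho_{n+1}=f_n+\bar f_n-\sum_{j=0}^{n-1}f_j\bar f_{n-1-j}=\nabla E_n(u).
\end{equation}
The last equality is obtained by differentiating $\langle L_u^n\Pi u,\Pi u\rangle$ with respect to $u$.

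The following proposition provides the Lax pair. For $F=z^2$ it is the classical pair of \cite{BK,Na}, with $B_\pm=D^2-2(D_\pm u)$. The residue identity in the proof is a form of the bilinear identity of KP theory \cite{Di}.

\begin{proposition}\label{prop:lax}
For every real polynomial $F$ of degree $d$, there are differential operators
$$
B_\pm=F(-D)+\sum_{j=0}^{d-2}b_j^\pm(-D)^j,\qquad b_j^\pm\in\cA_\pm,
$$
such that $AB_+-B_-A$ is the multiplication by $-DG_F(u)$.
\end{proposition}

\begin{proof}
Set $p_+=D_+\log\rho$, $g=z+u-p_+$ and $q_\pm=1+z^{-1}D_\pm\rho$. By \eqref{BK2},
\begin{equation}\label{qpm}
zq_-=g\rho,\qquad zq_+=g\rho+D\rho .
\end{equation}
We adjoin to the ring of series a symbol $\psi_+$, with the rule $D\psi_+=(p_+-z)\psi_+$, and set $\psi_-=A\psi_+=g\psi_+$. Then $D\psi_-=(p_--z)\psi_-$, where, by \eqref{qpm},
$$
p_-=p_++Dg/g=D_-\log\rho+Dq_-/q_- .
$$
The series $p_\pm$ is $O(z^{-1})$ and has its coefficients in $\cA_\pm$. By induction on $j$,
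\begin{equation}\label{powers}
(-D)^j\psi_\pm/\psi_\pm-z^j\ \text{ is $O(z^{j-2})$, with coefficients in $\cA_\pm$}.
\end{equation}

For a differential operator $B$ with coefficients in $C_b^\infty$, let $I_\pm(B)=\Res(q_\pm B\psi_\pm/\psi_\pm)$. We claim that $I_\pm(B)=0$. Note that $I_\pm(bB)=bI_\pm(B)$ for every function $b$, and that $I_\pm(1)=0$. Assume the claim for operators of order less than $j$, where $j\ge1$. The series $h_l=A^l\psi_+/\psi_+$ satisfy $h_{l+1}=gh_l-Dh_l$, and \eqref{qpm} gives
$$
I_-(A^l)=\Res(h_{l+1}\rho/z),\qquad h_jq_+-h_{j+1}\rho/z=D(h_j\rho/z).
$$
Hence $I_+(A^j)-I_-(A^j)=DI_-(A^{j-1})=0$. On the other hand, $I_\pm(A^j)=I_\pm((-D)^j)$ by the induction hypothesis, and this function lies in $\cA_\pm$ by \eqref{powers}. Both functions therefore vanish, which proves the claim.

By \eqref{powers}, we can choose $b^\pm_{d-2},\dots,b_0^\pm\in\cA_\pm$ successively so that
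$$
B_\pm\psi_\pm=(F+\epsilon_\pm)\psi_\pm,\qquad\epsilon_\pm=O(z^{-1}).
$$
The relation $I_\pm(B_\pm)=0$ reads $\Res\epsilon_\pm=-D_\pm G_F(u)$. Consequently,
$$
(AB_+-B_-A)\psi_+=\bigl(g(\epsilon_+-\epsilon_-)-D\epsilon_+\bigr)\psi_+=\bigl(-DG_F(u)+O(z^{-1})\bigr)\psi_+ .
$$
In view of \eqref{powers}, a differential operator $B$ such that $B\psi_+/\psi_+=O(z^{-1})$ is zero. The result follows.
\end{proof}

\section{The resolvent of the Lax operator}\label{sec:res}
No equation is imposed on $u$ in this section. We write $R_z=(L-z)^{-1}$, and we note that the domain of $L^j$ is $H^j_+$. The spaces
$$
W_\pm=(x\pm i)H^\infty_\pm
$$
consist of functions holomorphic in $\C_\pm$. They contain the constants and $H^\infty_\pm$, and they are stable under $D$ and under multiplication by $\cH_\pm$. An element of $W_+\cap W_-$ has its spectrum in $\{0\}$ and lies in $(x+i)L^2$, so it is constant. We define
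$$
\cM_z=\{m\in W_+:\ \tilde m:=(z+A)m\in W_-\}.
$$

\begin{lemma}\label{lem:M}
Let $z\notin\sigma(L)$. Then $\dim\cM_z\le1$. If $m\in\cM_z\setminus\{0\}$, then $\tilde m(-iy)\ne0$ for large $y$, and $\tilde m^{(j)}(-iy)/\tilde m(-iy)\to0$ as $y\to+\infty$, for every $j\ge1$.
\end{lemma}

\begin{proof}
Let $\zeta=iy$ with $y\ge2\|R_z\|$, and let $f=mk_\zeta\in H^1_+$. Then
$$
(z+A)f+\frac{i}{x-\bar\zeta}f=\tilde mk_\zeta .
$$
Since $\tilde m\in W_-$, we have $\Pi(\tilde mk_\zeta)=\tilde m(\bar\zeta)k_\zeta$. Applying the two projectors, we get
$$
(z-L)f+\frac i{x-\bar\zeta}f=\tilde m(\bar\zeta)k_\zeta,\qquad\Pi_-(uf)=\Pi_-(\tilde mk_\zeta).
$$
As $|x-\bar\zeta|\ge y$ on $\R$, it follows that
$$
\|mk_\zeta\|+\|\tilde mk_\zeta\|\le C|\tilde m(\bar\zeta)|\,\|k_\zeta\|,
$$
with $C$ independent of $y$. In particular, the linear form $m\mapsto\tilde m(\bar\zeta)$ is injective on $\cM_z$.

Next, $\tilde m/(x-\zeta)$ belongs to $L^2_-$, with norm at most $Cy^{-1/2}|\tilde m(\bar\zeta)|$. Every $g\in L^2_-$ satisfies $|g(x)|\le\|g\|(4\pi|\im x|)^{-1/2}$. Hence $|\tilde m(x)|\le C|\tilde m(\bar\zeta)|$ on the disc $|x-\bar\zeta|\le y/2$, and Cauchy's estimates give the last assertion.
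\end{proof}

By a \emph{kernel} we mean a function $K(x,\zeta)$ on $\overline{\C_+}\times\C_+$ which is continuous in $x$ and holomorphic for $x\in\C_+$. We identify $K(\cdot,\zeta)$ with its restriction to $\R$. The \emph{range} of $K$ is the span of these functions, and its \emph{rank} is the dimension of the range. We write $K\ge0$ if all the matrices $(K(\zeta_j,\zeta_l))$ are nonnegative, and we set $(f\otimes\bar g)(x,\zeta)=f(x)\overline{g(\zeta)}$. Two facts from linear algebra will be used. An upper bound on the rank is preserved by pointwise limits. If $0\le K_1\le K_2$ and $K_2$ has finite rank, then the range of $K_1$ is contained in that of $K_2$.

For $z\notin\sigma(L)$, we introduce the kernel
\begin{equation}\label{K}
K_z(x,\zeta)=2\pi\bigl(i(x-\bar\zeta)\,R_zk_\zeta(x)-R_z^2k_\zeta(x)\bigr).
\end{equation}
It satisfies
\begin{equation}\label{Ksym}
K_z(\zeta,\zeta')=\overline{K_{\bar z}(\zeta',\zeta)},\qquad\lim_{z\to i\infty}zK_z(\zeta,\zeta')=1,\qquad\zeta,\zeta'\in\C_+ .
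\end{equation}
For decaying potentials, the commutator of $L$ with $x$ is a multiple of the identity up to a term of rank one, a fact exploited in \cite{Wu,Su,Ge}. The next proposition is the form which this property takes for bounded potentials.

\begin{proposition}\label{prop:K}
Let $z\notin\sigma(L)$. The range of $K_z$ is contained in $\cM_z$, so $K_z$ has rank at most one. Moreover, the value at $-iy$ of $(z+A)K_z(\cdot,iy)$ tends to $1$ as $y\to+\infty$.
\end{proposition}

\begin{proof}
The functions $g=R_zk_\zeta$ and $h=R_zg$ belong to $H^\infty_+$, so $K_z(\cdot,\zeta)\in W_+$. By \eqref{AL},
$$
(z+A)g=-k_\zeta+\Pi_-(ug),\qquad(z+A)h=-g+\Pi_-(uh).
$$
Since $[A,ix]=-1$, we obtain
$$
(z+A)K_z(\cdot,\zeta)=1+2\pi i(x-\bar\zeta)\Pi_-(ug)-2\pi\Pi_-(uh)\in W_- .
$$
The value of this function at $\bar\zeta$ is $1-2\pi\Pi_-(uh)(\bar\zeta)=1+O(\|k_\zeta\|^2)$.
\end{proof}

We now turn to generalized eigenfunctions. For $\alpha,\beta\in\R$, let
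$$
\cE(\alpha,\beta)=\bigl\{\Psi\in C_b^\infty:\ \spec\Psi\subset[-\alpha,\infty),\ \ \spec A\Psi\subset(-\infty,-\beta]\bigr\}.
$$
For a bounded function $f$, we set $\mathrm M(f)=\lim_{y\to\infty}\frac1\pi\int\frac{y f(x)}{x^2+y^2}\,dx$ when this limit exists.

\begin{lemma}\label{lem:band}
Let $\alpha<\beta$ and $\Psi_1,\Psi_2\in\cE(\alpha,\beta)$. Then $\mathrm M(\Psi_1\bar\Psi_2)$ exists. For every $\chi\in L^2$ with $\spec\chi\subset[\alpha,\beta]$, we have $\chi\Psi_1\in H^1_+$ and
\begin{equation}\label{isom}
\langle\chi\Psi_1,\chi\Psi_2\rangle=\mathrm M(\Psi_1\bar\Psi_2)\|\chi\|^2,\qquad L(\chi\Psi_1)=(D\chi)\Psi_1 .
\end{equation}
In particular, $\mathrm M(\Psi_1\bar\Psi_2)$ is an inner product on $\cE(\alpha,\beta)$.
\end{lemma}

\begin{proof}
Let $\kappa=\beta-\alpha$. The spectrum of $\Psi_1\overline{A\Psi_2}$ lies in $[\kappa,\infty)$, and that of $(A\Psi_1)\bar\Psi_2$ lies in $(-\infty,-\kappa]$. By \eqref{green}, $\Psi_1\bar\Psi_2$ is therefore the sum of a constant and of a bounded function with no spectrum in $(-\kappa,\kappa)$. The latter has a bounded primitive, so the constant is $\mathrm M(\Psi_1\bar\Psi_2)$.

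This gives the first identity when $\hat\chi\in C_c^\infty(\alpha,\beta)$, and the general case follows by density. For the second one, observe that $\chi\Psi_1\in H^1_+$, that $\chi A\Psi_1\in L^2_-$, and that $A(\chi\Psi_1)=\chi A\Psi_1-(D\chi)\Psi_1$.
\end{proof}

The last result of this section comes from a bound on the density of states. It replaces the fact that, on the torus, consecutive eigenvalues of the Lax operator differ by at least one \cite{GK}. As in the theory of the spectral shift function, used for periodic potentials in \cite{Mo}, the bound reflects the fact that a Herglotz function has its argument in $[0,\pi]$.

We shall need the following consequence of the Sobolev embedding. For $j\ge0$ and $x\in\overline{\C_+}$, there is $v_{j,x}\in L^2_+$, bounded and continuous as a function of $x$, such that
\begin{equation}\label{eval}
f^{(j)}(x)=\langle(L+i)^{j+1}f,v_{j,x}\rangle,\qquad f\in H^{j+1}_+ .
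\end{equation}

\begin{proposition}[Simplicity of bands]\label{prop:simple}
If $\alpha<\beta$, then $\dim\cE(\alpha,\beta)\le1$.
\end{proposition}

\begin{proof}
For $x\in\overline{\C_+}$, let $\nu_x$ be the spectral measure of $v_{0,x}$ for $L$, multiplied by $1+\lambda^2$. If $J$ is a bounded Borel set, $\nu_x(J)$ is the squared norm of the linear form $f\mapsto f(x)$ on the range of $\one_J(L)$. If $x\in\C_+$, then $k_x=(L-i)v_{0,x}$, and $\nu_x$ is the spectral measure of $k_x$.

Suppose that $\Psi_1,\Psi_2\in\cE(\alpha,\beta)$ are orthonormal. Let $x\in\R$, $J\subset[\alpha,\beta]$ and $\hat\chi(\xi)=\one_J(\xi)e^{-ix\xi}$, so that $\chi(x)=\|\chi\|^2=|J|/2\pi$. By \eqref{isom}, the functions $\chi\Psi_1$ and $\chi\Psi_2$ are orthogonal, have norm $\|\chi\|$, and lie in the range of $\one_J(L)$. Hence
\begin{equation}\label{lower}
2\pi\,d\nu_x(\lambda)\ge\bigl(|\Psi_1(x)|^2+|\Psi_2(x)|^2\bigr)\one_{[\alpha,\beta]}(\lambda)\,d\lambda .
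\end{equation}

We now derive an upper bound. Since $K_z$ has rank at most one, \eqref{Ksym} gives
$$
K_z(w,w)K_z(\zeta,\zeta)=K_z(w,\zeta)\overline{K_{\bar z}(w,\zeta)},\qquad w,\zeta\in\C_+ .
$$
Let $w$ tend to $x\in\R$. As $\|R_zk_w\|$ stays bounded, $(\im w)\langle R_zk_w,k_w\rangle$ tends to $0$, and we get
\begin{equation}\label{diag}
-2\pi K_z(\zeta,\zeta)\int\frac{d\nu_x(\lambda)}{(\lambda-z)^2}=K_z(x,\zeta)\overline{K_{\bar z}(x,\zeta)} .
\end{equation}
Take $\zeta=iy$ with $y\ge1$, and set
$$
e_y=\frac{k_\zeta}{\|k_\zeta\|},\qquad\omega(z)=\langle R_ze_y,e_y\rangle,\qquad\nu^y=\int_\R\nu_x\,|e_y(x)|^2dx .
$$
Note that $|e_y|^2$ is the Poisson kernel in the definition of $\mathrm M$. From \eqref{K},
$$
-K_z(\zeta,\zeta)=\omega(z)+\frac{\omega'(z)}{2y},\qquad -e_yK_z(\cdot,\zeta)=R_ze_y+2\pi k_\zeta R_z^2e_y,
$$
and $2\pi|k_\zeta|\le1/y$. Integrating \eqref{diag} against $|e_y|^2$, we find
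\begin{equation}\label{logder}
\bigl(\omega(z)+O(1/y)\bigr)\,2\pi\int\frac{d\nu^y(\lambda)}{(\lambda-z)^2}=\omega'(z)+O(1/y),
\end{equation}
locally uniformly for $z\notin\sigma(L)$.

Fix $\lambda_0\in(\alpha,\beta)$ and $\varepsilon>0$. Consider the path made of two segments which goes from $z_0=-\|u\|_{L^\infty}-1$ to $z_0+i\varepsilon$, and then to $\lambda_0+i\varepsilon$. Since $\|Le_y\|\le\|u\|_{L^\infty}+1$, the spectral measure of $e_y$ gives mass at least $\frac12$ to a fixed compact interval. Hence $\re\omega$ on the first segment, and $\im\omega$ on the second one, are bounded below by a positive constant independent of $y$.

We may thus divide \eqref{logder} by its first factor and integrate along the path. There $\im\omega\ge0$, so the argument of $\omega$ varies by at most $\pi$. Taking imaginary parts, we obtain
$$
2\pi\int\frac{\varepsilon\,d\nu^y(\lambda)}{(\lambda-\lambda_0)^2+\varepsilon^2}\le\pi+O(1/y).
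$$
We insert \eqref{lower} and let $y\to\infty$. This yields
$$
2\int_\alpha^\beta\frac{\varepsilon\,d\lambda}{(\lambda-\lambda_0)^2+\varepsilon^2}\le\pi,
$$
which is false for small $\varepsilon$.
\end{proof}

\section{The spectral measure of a stationary solution}\label{sec:spec}
Throughout this section, $F$ is a nonconstant real polynomial and $G_F(u)$ is constant. By Proposition~\ref{prop:lax},
\begin{equation}\label{inter}
AB_+=B_-A .
\end{equation}

\begin{lemma}\label{lem:ode}
If $z\notin\sigma(L)$ and $m\in\cM_z$, then $B_+(e^{-izx}m)=F(z)e^{-izx}m$.
\end{lemma}

\begin{proof}
We may assume $m\neq0$. The operator
$$
B_\pm(z)=e^{izx}B_\pm e^{-izx}=F(z-D)+\sum_jb^\pm_j(z-D)^j
$$
preserves $W_\pm$, and $(z+A)B_+(z)=B_-(z)(z+A)$. Hence $B_+(z)$ preserves the line $\cM_z$. Thus $B_+(z)m=\mu m$ for some $\mu\in\C$, and $B_-(z)\tilde m=\mu\tilde m$. Evaluate the last identity at $-iy$, divide by $\tilde m(-iy)$ and let $y\to+\infty$. Since $b_j^-\in\cA_-$, Lemma~\ref{lem:M} gives $\mu=F(z)$.
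\end{proof}

For $x\in\overline{\C_+}$ and $\zeta\in\C_+$, define complex measures on $\R$ by
$$
\mu_{x,\zeta}(J)=\bigl(\one_J(L)k_\zeta\bigr)(x),\qquad d\Gamma(\lambda)=2\pi e^{-i\lambda(x-\bar\zeta)}\,d\mu_{x,\zeta}(\lambda).
$$
By \eqref{eval}, the total variation of each $\partial_x^j\mu_{x,\zeta}$ is bounded uniformly in $x$. These measures are supported in $\sigma(L)$, which is bounded below. Hence the kernel
$$
\Gamma[\phi]=\int\phi(\lambda)\,d\Gamma(\lambda)
$$
is defined for every locally bounded Borel function $\phi$ which vanishes near $+\infty$. Its range lies in $C_b^\infty$, and $\Gamma[\phi]\ge0$ if $\phi\ge0$. Differential operators act on kernels in the variable $x$.

\begin{lemma}\label{lem:supp}
If $\phi$ vanishes on $\sigma(L)\setminus[\alpha,\beta]$, then the range of $\Gamma[\phi]$ is contained in $\cE(\beta,\alpha)$.
\end{lemma}

\begin{proof}
Split $[\alpha,\beta]$ into disjoint intervals $J_l$ of length at most $\varepsilon$, choose $\lambda_l\in J_l$, and set $f_l=2\pi\one_{J_l}(L)\phi(L)e^{i\bar\zeta L}k_\zeta$. As $\varepsilon\to0$, the sums $\sum_le^{-i\lambda_lx}f_l(x)$ converge to $\Gamma[\phi](x,\zeta)$, pointwise and boundedly on $\R$. Their spectra lie in $[-\beta,\infty)$. By \eqref{AL},
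$$
A\sum_le^{-i\lambda_lx}f_l=\sum_le^{-i\lambda_lx}(\lambda_l-L)f_l+\sum_le^{-i\lambda_lx}\Pi_-(uf_l).
$$
The first sum on the right is $O(\varepsilon)$ uniformly in $x$, by the bound on the total variation of $\mu_{x,\zeta}$. The second one has its spectrum in $(-\infty,-\alpha]$. We conclude by passing to the limit in the sense of tempered distributions.
\end{proof}

The stationary equation takes the following form in terms of $\Gamma$.

\begin{proposition}\label{prop:key}
For every polynomial $g$ and every $\phi\in C_c^\infty(\R)$,
\begin{equation}\label{key}
g(B_+)\,\Gamma[\phi']=\Gamma\bigl[(g(F)\phi)'\bigr].
\end{equation}
\end{proposition}

\begin{proof}
Fix $\zeta$. For $z\notin\R$, let
$$
H_z(x)=2\pi e^{-iz(x-\bar\zeta)}R_zk_\zeta(x)=2\pi e^{-iz(x-\bar\zeta)}\int\frac{d\mu_{x,\zeta}(\lambda)}{\lambda-z}.
$$
Then $\partial_zH_z=-e^{-iz(x-\bar\zeta)}K_z$. By Proposition~\ref{prop:K} and Lemma~\ref{lem:ode},
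$$
(B_+-F(z))\,\partial_zH_z=0 .
$$
For each fixed $x\in\R$ and $j\ge0$, the boundary values $\partial_x^jH_{\lambda\pm i0}(x)$ exist as distributions in $\lambda$. By the Stieltjes inversion formula, their difference is $2\pi i\,\partial_x^j\Gamma$. Hence $(B_+-F(\lambda))\partial_\lambda\Gamma=0$. Testing against $\phi$ gives \eqref{key} for $g(t)=t$. The general case follows by iteration and linearity.
\end{proof}

The next proposition is the central step of the proof.

\begin{proposition}[Finite-band structure]\label{prop:finite}
There is a finite set $Z\subset\R$ such that
\begin{equation}\label{structure}
d\Gamma=\gamma(\lambda)\,d\lambda+\sum_{c\in Z}\pi_c\,\delta_c,
\end{equation}
where $\gamma(\lambda)$ and $\pi_c$ are nonnegative kernels, and $\gamma$ is constant on each component of $\R\setminus Z$. On such a component, either $\gamma=0$, or $\gamma=\Psi\otimes\bar\Psi$ with $\mathrm M(|\Psi|^2)=1$.
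\end{proposition}

\begin{proof}
\emph{Step 1.} For $\lambda_0\in\R$, set
$$
\Theta(h,\lambda_0)=\Gamma\bigl[h(F)F'\,\one_{(-\infty,\lambda_0]}\bigr].
$$
We claim that the range of this kernel lies in $\cE(\lambda_0,\lambda_0)$ when $h$ is a polynomial or the indicator function of an open set. The condition on the spectrum of $\Theta$ follows from Lemma~\ref{lem:supp}, so only $A\Theta$ has to be considered.

Let $h=g'$ be a polynomial. Choose $\phi\in C_c^\infty(\R)$ with $0\le\phi\le1$, equal to $1$ near $\sigma(L)\cap(-\infty,\lambda_0]$ and to $0$ on $[\lambda_0+\varepsilon,\infty)$. By \eqref{key} and \eqref{inter},
$$
A\Gamma[h(F)F'\phi]=g(B_-)A\Gamma[\phi']-A\Gamma[g(F)\phi'] .
$$
On $\sigma(L)$, the function $\phi'$ vanishes outside $[\lambda_0,\lambda_0+\varepsilon]$. Moreover, the coefficients of $B_-$ have their spectra in $(-\infty,0]$. By Lemma~\ref{lem:supp}, the right side therefore has its spectrum in $(-\infty,-\lambda_0]$. Letting $\varepsilon\to0$ proves the claim for polynomials. On a compact interval, the indicator function of an open set is a bounded pointwise limit of polynomials, so the other case follows by dominated convergence.

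\emph{Step 2.} Fix $\lambda_0$, and let $h$ be the indicator function of $\{t:|t-F(\lambda_0)|>\varepsilon\}$. Then $h(F)$ vanishes on some interval $[\lambda_0-\delta,\lambda_0+\delta]$, and so
$$
\Theta(h,\lambda_0-\delta)=\Theta(h,\lambda_0)=\Theta(h,\lambda_0+\delta).
$$
By Step 1, the range of this kernel lies in $\cE(\lambda_0-\delta,\lambda_0+\delta)$. By Proposition~\ref{prop:simple}, its rank is at most one.

Call $\lambda_0$ \emph{regular} if the finite set $F^{-1}(F(\lambda_0))$ contains no eigenvalue of $L$. This excludes at most countably many values. Letting $\varepsilon\to0$, we conclude that $\Theta(1,\lambda_0)$ has rank at most one for every regular $\lambda_0$.

\emph{Step 3.} We show that the ranges of all the kernels $\Gamma[\phi]$ lie in one finite-dimensional space. Let $I$ be a component of $\{\lambda\in\R:F'(\lambda)\ne0\}$, and let $\lambda_1<\lambda_2$ be regular points of $I$. Then
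$$
\Gamma\bigl[|F'|\one_{(\lambda_1,\lambda_2]}\bigr]=\pm\bigl(\Theta(1,\lambda_2)-\Theta(1,\lambda_1)\bigr)
$$
is a nonnegative kernel of rank at most two. Its range contains that of $\Gamma[\phi]$ for every bounded $\phi\ge0$ vanishing outside $(\lambda_1,\lambda_2]$, because $\phi\le C|F'|$ there. By linearity, the sign condition on $\phi$ can be dropped.

As $(\lambda_1,\lambda_2]$ increases to $I$, these ranges increase, so they stabilize. Thus $I$ contributes a space of dimension at most two. It remains to consider the atoms of $\Gamma$ at the zeros $c$ of $F'$. These have rank at most one by Proposition~\ref{prop:K}, since
$$
2\pi\mu_{x,\zeta}(\{c\})=\lim_{\varepsilon\to0}\varepsilon^2K_{c+i\varepsilon}(x,\zeta).
$$

\emph{Step 4.} Let $V$ be the span of the ranges of $\Gamma[\phi']$, for $\phi\in C_c^\infty(\R)$. This space is finite-dimensional by Step 3, and invariant under $B_+$ by \eqref{key}. Let $g$ be the characteristic polynomial of $B_+$ on $V$. Then \eqref{key} shows that $g(F(\lambda))\,\partial_\lambda\Gamma=0$. Since $\Gamma$ is a measure, \eqref{structure} holds, with $Z$ the set of real zeros of $g\circ F$.

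Finally, let $[\alpha,\beta]\subset\R\setminus Z$, with $\alpha<\beta$. On this interval, $\gamma=\Gamma[\one_J]/|J|$ for every subinterval $J$. Taking $J$ near $\alpha$, and then near $\beta$, we see from Lemma~\ref{lem:supp} that the range of $\gamma$ lies in $\cE(\alpha,\beta)$. If $\gamma\ne0$, Proposition~\ref{prop:simple} gives $\gamma=\Psi\otimes\bar\Psi$, and therefore
$$
\one_{[\alpha,\beta]}(L)k_\zeta=\overline{\Psi(\zeta)}\,\chi\Psi,\qquad\chi(x)=\frac1{2\pi}\int_\alpha^\beta e^{i\lambda(x-\bar\zeta)}d\lambda .
$$
The squared norm of the left side equals its value at $\zeta$. Since $\chi(\zeta)=\|\chi\|^2$, identity \eqref{isom} gives $\mathrm M(|\Psi|^2)=1$.
\end{proof}

\section{Classification of stationary solutions}\label{sec:class}
We now pass from the spectral measure to the potential. Given a datum, we define linear forms on entire functions of $z$ by
$$
\ell_j(f)=
\begin{cases}
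\dfrac{f(\alpha_j)}{|Q'(\alpha_j)|^{1/2}}-e^{i\theta_j}\dfrac{f(\beta_j)}{|Q'(\beta_j)|^{1/2}}&\text{for a band},\\[12pt]
if'(\alpha_j)-(\theta_j+i\eta_j)f(\alpha_j)&\text{for a point},
\end{cases}
$$
so that $\varphi_j(x)=\ell_j(e^{-izx})$. Let $P(z,x)=z^N+p_1(x)z^{N-1}+\dots+p_N(x)$ have smooth coefficients, with the convention $p_1=0$ if $N=0$. The conditions
\begin{equation}\label{cond}
\ell_j\bigl(e^{-izx}P(z,x)\bigr)=0,\qquad1\le j\le N,
\end{equation}
mean that the operator $(-D)^N+p_1(-D)^{N-1}+\dots+p_N$ annihilates the linearly independent functions $\varphi_j$. If they hold for all $x\in\R$, then $\tau$ has no real zero, and Liouville's formula for the Wronskian gives
\begin{equation}\label{abel}
p_1=D\tau/\tau,\qquad\text{hence}\qquad p_1+\bar p_1=2\im(\tau'/\tau).
\end{equation}

\begin{proposition}\label{prop:direct}
Let $F$ be a nonconstant real polynomial such that $G_F(u)$ is constant. Then $u$ is the multiphase profile of a datum which satisfies \eqref{chord} and \eqref{spectrum}.
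\end{proposition}

\begin{proof}
\emph{Step 1: $K_z$ is rational.} Write $X=x-\bar\zeta\in\C_+$ and $[\gamma]_c=\gamma(c+0)-\gamma(c-0)$. By \eqref{K} and \eqref{structure},
$$
K_z=\int\partial_\lambda\Bigl(\frac{e^{i\lambda X}}{\lambda-z}\Bigr)d\Gamma(\lambda)
=\sum_{c\in Z}\Bigl(\frac{e^{icX}}{z-c}\,[\gamma]_c+\pi_c\,\partial_\lambda\Bigl(\frac{e^{i\lambda X}}{\lambda-z}\Bigr)\Big|_{\lambda=c}\Bigr).
$$
Thus $K_z$ is rational in $z$, with poles in $Z$, and
\begin{equation}\label{polar}
e^{-izX}K_z=-\frac{\pi_c}{(z-c)^2}+\frac{[\gamma]_c}{z-c}+O(1)\qquad\text{as }z\to c .
\end{equation}

\emph{Step 2: factorization.} Clearing denominators and removing common zeros, we write $K_z(x,i)$ as the product of a scalar rational function and of a polynomial $P(z,x)$ in $z$ such that $P(c,\cdot)\not\equiv0$ for every $c\in\C$. By the limit in \eqref{Ksym}, the leading coefficient of $P$ does not depend on $x$. We normalize it to $1$, and call $N$ the degree of $P$. Since $K_z$ has rank at most one,
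$$
K_z(x,\zeta)=\frac{K_z(x,i)\overline{K_{\bar z}(\zeta,i)}}{K_z(i,i)}=\frac{P(z,x)\overline{P(\bar z,\zeta)}}{Q(z)}
$$
for some real rational function $Q$.

For all but finitely many $z\notin\R$, we have $P(z,\cdot)\in\cM_z$. Hence the coefficients of $P$ belong to $W_+$, and those of
$$
\tilde P=(z+A)P=z^{N+1}+(u+p_1)z^N+\cdots
$$
belong to $W_-$. For the same values of $z$, Proposition~\ref{prop:K} gives
$$
Q(z)=\lim_{y\to+\infty}\tilde P(z,-iy)\,\overline{P(\bar z,iy)} .
$$
As a limit of monic polynomials of degree $2N+1$, $Q$ is itself such a polynomial. Its coefficient of $z^{2N}$ is the limit at $-i\infty$ of the function $u+p_1+\bar p_1\in W_-$. This function is real on $\R$, so it lies in $W_+\cap W_-$ and is constant. Therefore
\begin{equation}\label{trace}
u+p_1+\bar p_1=-(\text{sum of the zeros of }Q).
\end{equation}

\emph{Step 3: the zeros of $Q$.} Let $\Psi_z=e^{-izx}P(z,\cdot)$, which is a nonzero function for every $z$. Then
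$$
e^{-izX}K_z=\Psi_z\otimes\overline{\Psi_{\bar z}}\,/\,Q(z).
$$
Comparing with \eqref{polar}, we see that the zeros of $Q$ are real and of order at most two, and that $Z$ may be taken to be the set of these zeros. At a simple zero $c$,
\begin{equation}\label{simplezero}
\pi_c=0,\qquad[\gamma]_c=\Psi_c\otimes\bar\Psi_c/Q'(c).
\end{equation}
At a double zero $c$, set $\Xi=\partial_z\Psi_z|_{z=c}-\frac{Q'''(c)}{6Q''(c)}\Psi_c$. Then
\begin{equation}\label{doublezero}
\pi_c=-\frac{2}{Q''(c)}\Psi_c\otimes\bar\Psi_c,\qquad[\gamma]_c=\frac2{Q''(c)}\bigl(\Xi\otimes\bar\Psi_c+\Psi_c\otimes\bar\Xi\bigr).
\end{equation}
In this case $Q''(c)<0$, and $e^{icx}\Psi_c$ is an eigenfunction of $L$. In particular $\Psi_c\in L^2$, so that $\mathrm M(|\Psi_c|^2)=0$.

We go through the zeros from left to right. Near $-\infty$ we have $Q<0$ and $\gamma=0$. Assume that this is still true just to the left of a zero $c$.

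Suppose first that $c$ is double. Then $[\gamma]_c=\gamma(c+0)\ge0$. The second kernel in \eqref{doublezero} would be indefinite if $\Xi$ and $\Psi_c$ were independent, so $\Xi=t\Psi_c$ for some $t\in\C$. Hence $\gamma(c+0)$ is a multiple of $\Psi_c\otimes\bar\Psi_c$, and the normalization in Proposition~\ref{prop:finite} forces $\gamma(c+0)=0$. Thus $t=-i\theta$ with $\theta\in\R$. This is condition \eqref{cond} for a point located at $c$. To the right of $c$, we again have $Q<0$ and $\gamma=0$.

Suppose next that $c=\alpha$ is simple. Then $Q'(\alpha)>0$ and $\gamma(\alpha+0)=\Psi_\alpha\otimes\bar\Psi_\alpha/Q'(\alpha)$. If $\alpha$ is the last zero, we call it $a$. Otherwise, let $\beta$ be the next zero. It is simple, because $Q>0$ on $(\alpha,\beta)$, whereas $Q\le0$ near a double zero. By \eqref{simplezero},
$$
0\le\gamma(\beta+0)=\frac{\Psi_\alpha\otimes\bar\Psi_\alpha}{|Q'(\alpha)|}-\frac{\Psi_\beta\otimes\bar\Psi_\beta}{|Q'(\beta)|}.
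$$
Hence $\gamma(\beta+0)=t\gamma(\alpha+0)$ with $0\le t<1$, and the normalization forces $t=0$. The functions $\Psi_\alpha/|Q'(\alpha)|^{1/2}$ and $\Psi_\beta/|Q'(\beta)|^{1/2}$ therefore differ by a constant factor $e^{i\theta}$. This is condition \eqref{cond} for the band $[\alpha,\beta]$. To the right of $\beta$, we again have $Q<0$ and $\gamma=0$.

Since $Q>0$ near $+\infty$, the process ends with a simple zero $a$. As $\deg Q=2N+1$, we have obtained a datum with $N$ indices, whose polynomial is $Q$, and for which \eqref{cond} holds.

\emph{Step 4: conclusion.} Formula \eqref{profile} follows from \eqref{abel} and \eqref{trace}. The functions $k_\zeta$ span a dense subspace of $L^2_+$, so $\sigma(L)$ is the support of $\Gamma$. This gives \eqref{spectrum}.

Finally, Lemma~\ref{lem:ode} and continuity in $z$ give $B_+\Psi_z=F(z)\Psi_z$ for all $z\in\C$. For a band, $\Psi_{\alpha_j}$ and $\Psi_{\beta_j}$ are proportional, whence $F(\alpha_j)=F(\beta_j)$. For a point, we use the identity $(B_+-F(z))\partial_z\Psi_z=F'(z)\Psi_z$ at $z=\alpha_j$. There $\partial_z\Psi_z$ is proportional to $\Psi_z$, whence $F'(\alpha_j)=0$.
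\end{proof}

It remains to check that every datum gives a bounded function, and to compute $G_F$ on it. For this we use the residue method of Dobrokhotov and Krichever \cite{DK}, in a form which treats bands and points together.

\begin{proposition}\label{prop:conv}
For every datum, $\tau$ has no zero in $\overline{\C_+}$, and the profile $u$ belongs to $C_b^\infty$. The polynomial $Q$ is determined by $u$. If a real polynomial $F$ satisfies \eqref{chord}, then $G_F(u)=F(a)$.
\end{proposition}

\begin{proof}
\emph{Step 1: residues.} We have $Q'(\alpha_j)>0>Q'(\beta_j)$ for a band, and $Q''(\alpha_j)<0$ for a point. For a polynomial $S(z)$, set
\begin{align*}
X_j(S)&=\frac{S(\alpha_j)}{|Q'(\alpha_j)|^{1/2}},&Y_j(S)&=\frac{S(\beta_j)}{|Q'(\beta_j)|^{1/2}}&&\text{for a band},\\
X_j(S)&=\frac{S(\alpha_j)}{|Q''(\alpha_j)/2|^{1/2}},&Y_j(S)&=\frac{S'(\alpha_j)-\eta_jS(\alpha_j)}{|Q''(\alpha_j)/2|^{1/2}}&&\text{for a point}.
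\end{align*}
The conditions $\ell_j(e^{-izx}S)=0$ take the form
\begin{equation}\label{w}
Y_j(S)=w_jX_j(S),\qquad 1\le j\le N,
\end{equation}
where $w_j=e^{i(\beta_j-\alpha_j)x-i\theta_j}$ for a band, and $w_j=i(x-\theta_j)$ for a point.

We consider \eqref{w} for arbitrary $w_j$ in the Riemann sphere, where $w_j=\infty$ means $X_j(S)=0$. Let $\Delta_j^+$ be the closed unit disc for a band, and $\{\re w\le0\}\cup\{\infty\}$ for a point. Let $\Delta_j^-$ be the closure of its complement. The sets $\Delta^\pm=\prod_j\Delta^\pm_j$ are compact, and $w(x)\in\Delta^\pm$ for $x\in\overline{\C_\pm}$.

Let $g$ be a real rational function which is regular at $\alpha_j$ and $\beta_j$. The sum of the residues of $gS_1S_2^*/Q$ on $\{\alpha_j,\beta_j\}$ is
\begin{equation}\label{res}
\begin{cases}
g(\alpha_j)X_j(S_1)\overline{X_j(S_2)}-g(\beta_j)Y_j(S_1)\overline{Y_j(S_2)},\\[3pt]
-g'(\alpha_j)X_j(S_1)\overline{X_j(S_2)}-g(\alpha_j)\bigl(Y_j(S_1)\overline{X_j(S_2)}+X_j(S_1)\overline{Y_j(S_2)}\bigr),
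\end{cases}
\end{equation}
for a band and for a point respectively.

\emph{Step 2: solvability.} Let $w\in\Delta^+$, and let $S$ satisfy \eqref{w} with $\deg S<N$. Take $g=z-a$ and $S_1=S_2=S$. Then \eqref{res} is at most $-(\beta_j-\alpha_j)|X_j(S)|^2$ for a band, and at most $-|X_j(S)|^2$ for a point. The function $gSS^*/Q$ is regular at $a$ and is $O(z^{-2})$, so these quantities add up to zero. Hence $S$ vanishes at every $\alpha_j$, and $S=0$.

Similarly, let $w\in\Delta^-$, and let $S$ satisfy \eqref{w} with $\deg S\le N$ and $S(a)=0$. With $g=(z-a)^{-1}$, each quantity \eqref{res} is bounded below by a positive multiple of $|X_j(S)|^2$. Their sum is again zero, and so $S=0$.

Consequently, for $w\in\Delta^+$, the system \eqref{w} has a unique monic solution $P$ of degree $N$. For $w\in\Delta^-$, it has a unique monic solution $P_-$ of degree $N+1$ such that $P_-(a)=0$. By Cramer's rule, the coefficients of $P$ and $P_-$ are holomorphic in $w$ near $\Delta^+$ and $\Delta^-$ respectively.

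We now put $w=w(x)$. The determinant of the first system is a nonzero multiple of $\tau(x)$, so $\tau$ has no zero in $\overline{\C_+}$. The coefficients of $P$ are bounded and holomorphic in a half-plane $\im x>-\delta$, so they belong to $\cH_+$. By \eqref{abel}, $u\in C_b^\infty$. Likewise, the coefficients of $P_-$ belong to $\cH_-$. The limits of $w(x)$ show that, uniformly in $\re x$,
\begin{equation}\label{limits}
\lim_{\im x\to+\infty}P=\prod_j(z-\beta_j),\qquad\lim_{\im x\to-\infty}P_-=(z-a)\prod_j(z-\alpha_j).
\end{equation}

\emph{Step 3: computation of $\rho$.} Let $x$ be real, so that $|w_j|=1$ for a band and $\re w_j=0$ for a point. If $S_1$ and $S_2$ satisfy \eqref{w}, the two lines of \eqref{res} become
\begin{equation}\label{res2}
\bigl(g(\alpha_j)-g(\beta_j)\bigr)X_j(S_1)\overline{X_j(S_2)}\qquad\text{and}\qquad-g'(\alpha_j)X_j(S_1)\overline{X_j(S_2)} .
\end{equation}
They vanish for $g=1$. The residues of $PP^*/Q$ add up to $1$, and hence
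\begin{equation}\label{Pa}
|P(a,x)|^2=Q'(a)>0 .
\end{equation}

The polynomial $\tilde P=(z+A)P$ also satisfies \eqref{w}, because $e^{-izx}\tilde P=A(e^{-izx}P)$. The residues of $\tilde PP^*/Q$ add up to $u+p_1+\bar p_1+a+\sum_j(\alpha_j+\beta_j)$, which is zero by \eqref{profile} and \eqref{abel}. Therefore $\tilde P(a,x)=0$, that is, $\tilde P=P_-$. By \eqref{limits}, the coefficients of $\tilde PP^*-Q$ lie in $\cA_-$. Lemma~\ref{lem:rho} now gives
\begin{equation}\label{rhoP}
\rho/z=PP^*/Q,\qquad D_+\log\rho=DP/P .
\end{equation}
Thus $G_F(u)$ is the sum of the residues of $FPP^*/Q$. Under \eqref{chord}, this sum equals $F(a)$, by \eqref{res2} and \eqref{Pa}.

\emph{Step 4: uniqueness of $Q$.} If $P(\alpha_j,\cdot)$ or $P(\beta_j,\cdot)$ vanished identically, then by \eqref{w} the polynomial $P$ would be divisible by $(z-\alpha_j)(z-\beta_j)$ for all $x$. This contradicts \eqref{limits}. Together with \eqref{Pa} and \eqref{rhoP}, this shows that $Q$ is the least common denominator of the rational functions $z\mapsto\rho(z,x)/z$, $x\in\R$. These functions depend only on $u$.
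\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $G_F(u)$ is constant, then $u\in C_b^\infty$ by Lemma~\ref{lem:reg} in the Appendix, and Proposition~\ref{prop:direct} applies. Proposition~\ref{prop:conv} gives the converse and the value $F(a)$. It also shows that $N$, $a$, $\alpha_j$ and $\beta_j$ do not depend on the datum used to represent $u$. By \eqref{chord} and Rolle's theorem, each of the disjoint intervals $[\alpha_j,\beta_j]$ contains a zero of $F'$. Hence $N\le d-1$.
\end{proof}

\begin{remark}
By Step 2 above, a profile is a smooth function of $w(x)\in\prod_j\partial\Delta^+_j$. Replacing $w_j$ by $\infty$ for every point, we obtain a quasi-periodic function $u_\infty$ such that $u-u_\infty=O(1/|x|)$ at both ends of the line. In particular, no stationary equation has a bounded solution joining two different constants.
\end{remark}

\section{Multisolitons and traveling waves}\label{sec:appl}
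Both applications amount to selecting the appropriate data in Theorem~\ref{thm:main}.

\begin{proof}[Proof of Theorem~\ref{thm:sol}]
Let $u$ be a critical point. By Lemma~\ref{lem:reg}, $u\in H^\infty$, and by \eqref{grad}, $G_F(u)=0$ for the polynomial \eqref{Fmu}. Thus $u$ is a multiphase profile satisfying \eqref{chord}. Since $u$ tends to $0$ at infinity, the map $f\mapsto\Pi(uf)$ is compact from $H^1_+$ to $L^2_+$. The essential spectrum of $L$ is therefore $[0,\infty)$. By \eqref{spectrum}, $a=0$ and there is no band. Condition \eqref{chord} then says that the $\alpha_j$ are roots of $F'$.

Conversely, consider such a datum. Then $\tau=e^{-i(\alpha_1+\dots+\alpha_N)x}\tau_0(x)$, where $\tau_0$ is a polynomial of degree at most $N$. Its coefficient of $x^N$ is a nonzero Vandermonde determinant. By Proposition~\ref{prop:conv}, its zeros are $\bar\zeta_1,\dots,\bar\zeta_N$ with $\zeta_j\in\C_+$, and \eqref{profile} reduces to \eqref{Nsol}. In particular $u\in H^\infty$. Since $G_F(u)=F(0)=0$, it is a critical point.
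\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tw}]
The function $u(x-ct)$ solves \eqref{hier} if and only if $G_F(u)$ is constant for $F=z^{n+1}+cz$. The derivative $F'=(n+1)z^n+c$ has two real zeros if $n$ is even and $c<0$, and at most one otherwise. Each interval $[\alpha_j,\beta_j]$ contains such a zero. Hence $N\le2$, and $N=2$ is possible only in case (3). If $N=0$, then $u$ is constant. If $N=1$, then $\tau$ is a constant multiple of
$$
(x-\theta+ib)e^{-i\alpha x}\qquad\text{or}\qquad e^{-i\beta x}\bigl(1-re^{i(\kappa x-\theta)}\bigr),
$$
and \eqref{profile} and \eqref{chord} give cases (1) and (2).

We turn to the last assertion. If all the $\beta_j-\alpha_j$ are positive integers, then $w(x)$ is $2\pi$-periodic, and so is $u$. Conversely, assume that $u$ is $2\pi$-periodic. By \eqref{rhoP}, so is $DP/P$. Hence $P(z,x+2\pi)/P(z,x)$ does not depend on $x$, and it equals $1$ by \eqref{limits}. We have seen that $X_j(P)\not\equiv0$, so \eqref{w} shows that each $w_j$ is $2\pi$-periodic. This excludes points, and forces $\beta_j-\alpha_j$ to be an integer for every band.
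\end{proof}

\section{Appendix}

\begin{lemma}\label{lem:reg}
\begin{enumerate}
\item Let $F$ have degree $d\ge2$, and let $u\in C^s_b$ with $s>d-1$. If $G_F(u)$ is constant, then $u\in C_b^\infty$.
\item Every critical point of $E_n+\sum_{j<n}\mu_jE_j$ on $H^{n/2}(\R,\R)$, $n\ge1$, belongs to $H^\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $\log\rho=\sum_{j\ge1}t_jz^{-j}$, so that $t_j-\rho_j$ is a polynomial in $\rho_1,\dots,\rho_{j-1}$. For $j\ge1$, equation \eqref{BKeq} gives
$$
\rho_{j+1}-|D|\rho_j=-u\rho_j+\frac12|D|(t_j-\rho_j)+\frac12\sum_{l=1}^{j-1}\rho_l\,|D|t_{j-l}.
$$
By induction, $\rho_j+|D|^{j-1}u\in C_b^{s-j+2}$ for $1\le j\le d$. The equation thus implies $|D|^{d-1}u\in C_b^{s-d+2}$. Since $u$ is bounded, the Littlewood--Paley characterization of H\"older spaces gives $u\in C_b^{s+1}$. We conclude by iteration.

(2) If $n=1$, then $|D|u=u^2-\mu_0u\in L^2$, so $u\in H^1$. We may therefore assume that $u\in H^s$ with $s\ge\max(1,n/2)$. Multiplication by $u$ is then bounded on $H^r$ for $|r|\le s$. Hence the functions $f_j=L^j\Pi u$ satisfy
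$$
f_j\in H^{s-j},\qquad f_j-D^j\Pi u\in H^{s-j+1},\qquad0\le j\le n .
$$
The product maps $H^{r_1}\times H^{r_2}$ into $H^r$ when $r\le\min(r_1,r_2)$, $r_1+r_2>0$ and $r<r_1+r_2-\frac12$. It follows that $f_j\bar f_l\in H^{s-n+1}$ whenever $j+l\le n-1$. Formula \eqref{grad} extends to $u$ by density, and the Euler--Lagrange equation shows that $|D|^nu\in H^{s-n+1}$. Thus $u\in H^{s+1}$, and we iterate.
\end{proof}

\end{document}
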